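# A Kolmogorov–Petrovskii test for all Lévy processes and random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient integral test, in terms of the Lévy triplet, for a real Lévy process to stay below a concave boundary near time zero. The boundary satisfies one growth condition. The process satisfies no moment, symmetry, sector or scaling assumption. The test is exact in Kolmogorov's sense, so it also decides the case limsup X_t/f(t) = 1. The same test holds at infinity for all Lévy processes and random walks. We also prove an exact test for Lévy and Lévy-type processes in ℝ^d.

## 1. The problem and previous results

Call f an *upper function at 0* for a real process X if, almost surely, X_t ≤ f(t) for all sufficiently small t. Upper functions at ∞ are defined in the same way. This classical notion is finer than the condition limsup X_t/f(t) ≤ 1. For Lévy processes and random walks the event in question has probability 0 or 1.

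Explicit exact tests were known for special processes or special boundaries:

- Brownian motion and walks with finite variance: Kolmogorov, Petrovskii [18], Erdős [9], Feller [11], Dvoretzky–Erdős [6].
- Stable processes: Khintchine [13], Breiman [4], Mijnheer [17].
- Subordinators: Fristedt [12], Pruitt [20].
- Linear boundaries: Rogozin [22], Erickson [10], Bertoin [2].

For general Lévy processes, the best results determine limsup X_t/f(t) or limsup |X_t|/f(t). Bertoin, Doney and Maller [3] treat powers of t, Savov [24] treats more general normings, and Einmahl [7] treats ℝ^d. For random walks see Klass [14], Pruitt [19] and Einmahl–Li [8]. These results do not say whether f is crossed when the limsup equals 1.

For Lévy-type processes, Kühn [15] gives separate sufficient conditions for the limsup to vanish and to be positive. Cho, Kim and Lee [5] obtain zero–infinity tests, and limsup laws up to constants, from exit-time, jump and heat-kernel estimates.

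Theorems 1–3 below are new. As far as I know, they are the first explicit exact tests for curved boundaries that apply to arbitrary Lévy processes and walks. The restrictions fall on the boundary: several of the older results allow monotone boundaries that are neither concave nor convex, and we do not treat those.

The proofs use mixtures of exponential martingales, as in Robbins–Siegmund [21] and [23], and the idea of replacing a curve by its tangents (see [16]). The new ingredients are a truncation of the jumps adapted to each tangent, and a measure on tangents that gives both bounds. No estimate of the law of X_t is needed.

## 2. Results

Let f: [0,∞) → ℝ be continuous and concave, with f(0) = 0 and right derivative f′. It need not be positive or monotone. Its tangent at t has intercept

$$c(t)=f(t)-tf'(t),$$

which is nondecreasing in t. Call f **admissible** if c > 0 and, for some R > 1,

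$$c(Rt)\ge 2c(t)\qquad(t>0).$$

These properties are needed only near the end, 0 or ∞, under consideration. Elsewhere one can continue c as a multiple of t and recover f from (f/t)′ = −c/t². Examples near 0 are t^κ(log log 1/t)^a with 0 < κ < 1, t log(1/t), −t^κ with κ > 1, and −e^{−1/t}.

The relative gap between tangent and curve, and the length of their contact, are

$$D(t,s)=\frac{c(t)+sf'(t)-f(s)}{c(t)},\qquad \lambda_k(t)=\operatorname{Leb}\{s\in[0,2t]:kD(t,s)\le1\}.$$

If f is C² and t²|f″(t)| ≍ c(t), then D(t,s) ≍ (s/t−1)² for s ∈ [t/2,2t], so λ_k(t) ≍ t/√(1+k).

For a real Lévy process with triplet (γ,σ²,ν), and y > 0, put

$$\beta(y)=\gamma+\frac{\sigma^2}{2y}+\int\Big(y\big(e^{\min(x/y,1)}-1\big)-x\mathbf 1_{|x|\le1}\Big)\nu(dx),$$

$$h(y)=\frac{\sigma^2}{y^2}+\int\min\Big(1,\frac{x^2}{y^2}\Big)\nu(dx),\qquad \tau(y)=\frac1{h(y)}\wedge\inf\{t:f(t)-t\beta(y)>y\}.$$

We set sup ∅ = 0. Integrands containing e^{−K} are 0 where K = ∞.

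**Theorem 1 (small times).** Let X be a real Lévy process other than a compound Poisson process with drift. An admissible f is an upper function at 0 if and only if all of the following hold.

(a) For some y₀ > 0, β(y) < f′(0+) for all y ≤ y₀.

(b) $\int_{(0,1]}\tau(y)\,\nu(dy)<\infty$.

(c) With y_t = sup{y ≤ y₀ : β(y) ≥ f′(t)} and K(t) = c(t)/y_t,

$$\int_0^1 \frac{e^{-K(t)}}{\lambda_{K(t)}(t)}\,dt<\infty.$$

The excluded processes are linear near 0. Condition (a) is automatic when f′(0+) = ∞. Condition (b) controls crossings by a single jump. For smooth f as above, (c) reads

$$\int_0^1\sqrt{1+K(t)}\;e^{-K(t)}\,\frac{dt}t<\infty .$$

For standard Brownian motion K = 2f′c, and this is a form of Kolmogorov's test. Applying the theorem to −X gives lower envelopes and two-sided tests.

For a random walk X_n = ξ₁+…+ξ_n with step law ν, use instead

$$\beta(y)=y\log \mathbb E\, e^{\min(\xi_1/y,1)},\qquad h(y)=\mathbb E\min(1,\xi_1^2/y^2).$$

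**Theorem 2 (large times).** Let X be any non-deterministic real Lévy process or random walk, and let f be admissible. Put y_t = sup{y > 0 : β(y) ≥ f′(t)} and K(t) = c(t)/y_t. Then f is an upper function at ∞ if and only if y_t < ∞ for all t and

$$\int_{(1,\infty)}\tau(y)\,\nu(dy)+\int_1^\infty\frac{e^{-K(t)}}{\lambda_{K(t)}(t)}\,dt<\infty .$$

Next let X be a Lévy-type process in ℝ^d started at 0. We use only that it is a semimartingale with differential characteristics b(X_{t−}), Q(X_{t−}), ν(X_{t−},dy), where |b(z)| + |Q(z)| + ∫min(1,|y|²)ν(z,dy) is locally bounded. Put

$$G(z,r)=\nu(z,\{|y|>r\}),\qquad \Sigma(z,r)=Q(z)+\int_{|y|\le r}yy^{\top}\nu(z,dy).$$

Assume that for some A ≥ 1, all small r, all |z| ≤ r and all ρ ≥ r³,

$$G(z,A\rho)\le A(1+G(0,\rho)),\qquad G(0,A\rho)\le A(1+G(z,\rho)),\tag{H1}$$

$$|\Sigma(z,r)-\Sigma(0,r)|\le A\Big(\frac{|\Sigma(0,r)|}{\log(1/r)}+r+r^2G(0,r/A)\Big).\tag{H2}$$

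Matrices carry the operator norm. These conditions hold for:

- every Lévy process;
- pure-jump processes with kernels comparable to |y|^{−d−α}dy;
- variable-order symbols |ξ|^{α(z)} with 0 < α(0) < 2 and α(z) − α(0) = O(1/|log|z||);
- equations dX = Ψ(X_−)dZ with Z any Lévy process, Ψ(0) invertible and Ψ(z) − Ψ(0) = O(1/|log|z||).

**Theorem 3 (Lévy-type processes).** Assume (H1) and (H2). Let f be concave and positive, with 1/3 + η ≤ tf′(t)/f(t) ≤ 1 − η for some η > 0. For unit vectors u put

$$K=K(t,u)=\frac{2f'(t)c(t)}{u\cdot\Sigma(0,f(t))u}.$$

Then |X_t| ≤ f(t) for all small t almost surely if and only if

$$\int_0^1G(0,f(t))\,dt+\int_0^1\!\!\int_{S^{d-1}}\frac{(1+K)^{(d-1)/2}e^{-K}}{\lambda_K(t)}\,du\,dt<\infty .$$

In particular, such f are upper functions for |X| exactly when they are for the Lévy process with frozen characteristics.

Convex boundaries reduce to known results. For powers, compare [3, Theorem 3.2].

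**Proposition 4.** Let X be a real Lévy process. Let f be continuous and convex, with f(0) = 0 and ℓ = f′(0+). Then f is an upper function at 0 if and only if X has bounded variation, its drift is at most ℓ, and, when the drift equals ℓ,

$$\int_{(0,1]}\min\{g^{-1}(y),\,y/m(y)\}\,\nu(dy)<\infty.$$

Here g(t) = f(t) − ℓt, g^{−1}(y) = sup{t ≤ 1 : g(t) ≤ y}, and m(y) = ∫₀^y ν((−∞,−x))dx.

Theorem 1 and Proposition 4 together settle the problem at 0 **for every real Lévy process and every logarithmico-exponential function** f with f(0+) = 0. Indeed, such an f is convex or concave near 0. If it is concave and nonlinear, tc′(t)/c(t) has a limit in [0,∞]. A positive limit makes f admissible. A zero limit gives f(t) ≥ t^{1/3} near 0, so f is an upper function by Khintchine's law of the iterated logarithm.

**Examples.** Let L_k denote the k-fold logarithm of the reciprocal of the variable.

1. Take a symmetric pure-jump process with ∫_{|x|≤r} x²ν(dx) = 1/L₂ for small r. It is known that limsup |X_t|/√t = √2 ([3]; [15, Example 2.5]). For f(t)² = 2t(1 + aL₃/L₂), Theorem 3 has K = L₂ + aL₃ + O(1). So f is an upper function for |X| exactly when a > 3/2. In particular, √(2t) is crossed at arbitrarily small times.

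2. Take a spectrally negative stable process with Laplace exponent θ^α, 1 < α < 2. Add independent compensated positive jumps with density x^{−1−α}/(L₁L₂^a) near 0. Let f(t) = αt^{1/α}((L₂ + bL₃)/(α−1))^{1−1/α}. Then β(y) = y^{1−α}(1 + o(1/L₂)), τ(y) ≍ y^αL₂^{1−α} and K = L₂ + bL₃ + o(1). So f is an upper function exactly when a > 2 − α and b > 3/2.

## 3. A measure on tangents

Constants in this section depend only on f and d unless stated otherwise. Take R ≥ 4, and put ε = log 2/log R and L = e⁴R². Then c(s) ≤ 2(s/t)^ε c(t) for s ≤ t.

Integrating (f/t)′ = −c/t² gives

$$f(s)-sf'(t)=s\int_s^t\frac{c(v)}{v^2}dv+\frac st c(t),\qquad D(t,s)=s\int_s^t\Big(1-\frac{c(v)}{c(t)}\Big)\frac{dv}{v^2}.$$

The first formula yields

$$f(s)-\ell s\le5(s/t)^\varepsilon(f(t)-\ell t)\qquad(s\le t,\ \ell\le f'(t)).\tag{1}$$

The second, restricted to v ∈ [s/2,s], yields

$$f(s)-sf'(t)\le-c(t)\qquad(s\ge Lt).\tag{2}$$

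We treat two settings together:

- **(I)** d = 1, U = {1} and N(x) = x.
- **(II)** U = S^{d−1}, N(x) = |x| and f ≍ c.

Let du be the uniform probability on U, and put

$$\Gamma=\Gamma(t,u;s,x)=\frac{u\cdot x-sf'(t)}{c(t)},\qquad w_k(t)=\frac{(1+k)^{(d-1)/2}}{\lambda_k(t)}.$$

Thus 1 − Γ = D(t,s) + (f(s) − u·x)/c(t). The function D(t,·) is convex and nonnegative, with D(t,0) = 1 and D(t,t) = 0. Hence w_k increases with k, and

$$\frac1{2t}\le w_k(t)\le\frac{(1+k)^d}t,\qquad w_{4k}\lesssim w_k.\tag{3}$$

**Lemma 5.** There are c₁, C₁ > 0 such that the following hold for all k ≥ 1 and s > 0.

(i) If N(x) ≤ f(s) and A > 1, then $\int_{s/A}^{As}\int_U e^{-k(1-\Gamma)}w_k(t)\,du\,dt\le C(A)$.

(ii) If N(x) ≥ f(s), then the set

$$V_k(s,x)=\{(t,u): s/L\le t\le Ls,\ kD(t,s)\le C_1,\ k(1-\Gamma)\le C_1\}$$

has w_k(t) du dt measure at least c₁.

*Proof.* Use logarithmic time, t = e^a and s = e^b. Define

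$$\varrho(a,b)=k\big(1-e^{-|\log c(e^a)-\log c(e^b)|}\big),\qquad \Phi(a,b)=\Big|\int_b^a\varrho(v,a)\,dv\Big|.$$

The function ϱ is a pseudometric, and it increases when the interval between its arguments is enlarged. So Φ(a,·) is convex and k-Lipschitz, and Φ(a,b) increases as a moves away from b. Therefore

$$I_a=\{b:\Phi(a,b)\le1\}=[l(a),r(a)]$$

has nondecreasing endpoints. By admissibility, I_a lies within distance log R + 2 of a.

We claim that, for every b and j ≥ 1,

$$\int_{\Phi(a,b)\le j}\frac{da}{|I_a|}\le4j,\qquad \int_{\Phi(a,b)\le1}\frac{da}{|I_a|}\ge\frac1{16}.\tag{4}$$

The properties just listed are invariant under translation and reflection, so take b = 0.

For the upper bound, let a₁ > 0 satisfy Φ(a₁,0) ≤ j. For 0 < a < a₁, the interval I_a contains [a − a/j, min(a₁, a + 1/ϱ(a,a₁))]. Hence 1/|I_a| ≤ j/a₁ + ϱ(a,a₁), whose integral over (0,a₁) is at most 2j. Negative a are symmetric.

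For the lower bound, reflect if necessary so that r(0) ≥ −l(0). Then |I_a| ≤ 2r(a) for a > 0. Put

$$a^*=\sup\{a:\Phi(a,0)\le1\},\qquad x_i=2^{1-i}a^*,\qquad \varrho_i=\varrho(x_{i+1},x_i)\quad(i\ge0).$$

The triangle inequality gives 1 < Φ(x₀,0) ≤ Σϱ_i x_i. For a ∈ (x_{i+2},x_{i+1}) we have Φ(a,0) ≤ 1 and r(a) ≤ x_i + 1/ϱ_i. So the second integral in (4) is at least

$$\frac18\sum_i\frac{\varrho_ix_i}{1+\varrho_ix_i}\ge\frac1{16}.$$

We now compare Φ with D. The formula for D gives

$$\tfrac st\Phi\le kD\le\Phi\quad(s\le t),\qquad \Phi\le kD\le\tfrac st\tfrac{c(s)}{c(t)}\Phi\quad(s\ge t).\tag{5}$$

It follows that

$$\Phi(a,b+2/k)\le1\ \Longrightarrow\ kD(t,s)\le 2e^2R.\tag{6}$$

Indeed, if b ≤ a then Φ(a,b) ≤ 3. If b > a then Φ(a,b) ≤ 1 and 2ϱ(a,b)/k ≤ 1, so c(s) ≤ 2c(t).

Contract the interval exp(I_a − 2/k) towards t by the factor 2e²R. By (6) and convexity, the result lies in the interval defining λ_k(t). Thus λ_k(t) ≳ t|I_a|. Conversely, at least half of that defining interval lies in [t/2,2t], and there Φ ≤ 2 by (5). Convexity of Φ(a,·) gives λ_k(t) ≲ t|I_a|. Hence

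$$dt/\lambda_k(t)\asymp da/|I_a|.$$

In setting (I), part (i) now follows from kD ≥ Φ/A and the first bound in (4). Part (ii) follows from (6) and the second bound in (4), applied at b + 2/k.

In setting (II) we have f(s) ≍ c(t) when t ≍ s. For |x| ≤ f(s),

$$\int_U e^{-k(f(s)-u\cdot x)/c(t)}du\lesssim k^{-(d-1)/2}.$$

For |x| ≥ f(s), the cap {u : u·x ≥ (1−1/k)|x|} has measure ≳ k^{−(d−1)/2}, and on it k(f(s) − u·x) ≲ c(t). These factors cancel the numerator of w_k. ∎

Let t_n = 2^{−n} for small times and t_n = 2^n for large times, and put B_n = (t_n/2,t_n] × U. Given any measurable function K(t,u) with values in [0,∞], define

$$\omega(dt,du)=w_{K(t,u)}(t)\,e^{-K(t,u)}\,dt\,du.$$

By (3), there is a constant A₀ such that

$$\omega(B_n\cap\{K\ge k\})\le A_0e^{-k/2}\qquad(k\ge0).\tag{7}$$

**Lemma 6 (divergence).** Suppose Σω(B_n) = ∞. For every n₀ there is a probability measure μ on {K < ∞} ∩ ⋃_{n≥n₀}B_n such that

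$$\int e^{K\Gamma(t,u;s,x)}\,\mu(dt,du)\le C_0\qquad\text{whenever }s>0,\ N(x)\le f(s).$$

The constant C₀ does not depend on n₀.

*Proof.* Write m_n = ω(B_n). Choose finitely many n ≥ n₀ with m_n > 0 and 1 ≤ Σm_n ≤ 1 + A₀. Put k_n = log(3A₀/m_n) ≥ 1.

In each chosen block, keep the part where K ≤ 2k_n. By (7) it has mass at least 2m_n/3. Let μ be the normalised restriction of ω to these parts. It suffices to bound ΣP_n, where P_n is the integral of e^{KΓ}dω over the part kept in B_n.

If Lt_n ≤ s, then Γ ≤ 0 by (2), so P_n ≤ m_n.

If η_n := 5(2s/t_n)^ε ≤ 1/4, then Γ ≤ η_n by (1). Hence P_n ≤ 3A₀z^{1−2η_n}, where z = m_n/(3A₀). Considering z ≥ η_n² and z < η_n² separately gives z^{1−2η_n} ≤ 5z + η_n. The η_n form a geometric sequence, so these P_n have bounded sum.

Boundedly many blocks remain, and on them t ≍ s. The part K < k_n contributes at most m_n e^{k_n} = 3A₀. Where k_n ≤ K ≤ 2k_n, the density of e^{KΓ}dω is ≲ w_{k_n}e^{−k_n(1−Γ)}, and Lemma 5(i) applies. ∎

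Now suppose Σω(B_n) < ∞, and let p_n ≥ n^{−2} be summable. For large n put

$$B_n^*=[t_n/(2L),Lt_n]\times U,\quad q_n=p_n+\omega(B_n^*),\quad \kappa_n=2\log(1/q_n),\quad K_n=K\wedge\kappa_n.$$

Then Σq_n < ∞, κ_n → ∞ and κ_n ≤ 4 log n. Also K_nΓ ≥ K_n − C₁ on V_{κ_n}(s,x).

**Lemma 7 (convergence).** For each large n let M^{n,t,u}, (t,u) ∈ B_n^*, be a jointly measurable family of nonnegative local martingales started at 1. Let E_n be the event that, for some s ∈ [t_n/2,t_n] and some x with N(x) ≥ f(s),

$$\sup_v M^{n,t,u}_v\ge e^{K_n(t,u)-C_1-1}\quad\text{for all }(t,u)\in V_{\kappa_n}(s,x).$$

Almost surely only finitely many E_n occur.

*Proof.* Let ω_n be the measure w_{κ_n}(t) dt du restricted to B_n^* ∩ {K ≥ κ_n/4}. By (3), the omitted part of B_n^* has w_{κ_n}-measure

$$\lesssim\kappa_n^de^{\kappa_n/4}\omega(B_n^*)\le\kappa_n^dq_n^{1/2}\to0.$$

So for large n, Lemma 5(ii) gives ω_n(V_{κ_n}(s,x)) ≥ c₁/2 for all the pairs (s,x) in question. Splitting at K = κ_n and using (3),

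$$\int e^{-K_n}d\omega_n\lesssim\omega(B_n^*)+\kappa_n^de^{-\kappa_n}\lesssim q_n .$$

Let W_n be the ω_n-measure of those (t,u) for which sup M^{n,t,u} ≥ e^{K_n−C₁−1}. The maximal inequality gives 𝔼W_n ≲ q_n, so W_n → 0 almost surely. But W_n ≥ c₁/2 on E_n. ∎

## 4. Proof of Theorem 1

We use setting (I). Cap the positive jumps at y, and define

$$X^y_t=X_t-\sum_{s\le t}(\Delta X_s-y)^+,\qquad M^y_t=\exp\frac{X^y_t-t\beta(y)}y,\qquad F_y(t)=\frac{f(t)-t\beta(y)}y.$$

By the Lévy–Khintchine formula, M^y is a martingale and 𝔼(M_t^y)^{1/2} = e^{−tH(y)}, where

$$H(y)=\frac{\sigma^2}{8y^2}+\frac12\int\big(e^{\min(x/y,1)/2}-1\big)^2\nu(dx),\qquad \frac h{16}\le H\le\frac h2.\tag{8}$$

Thus 𝔼((M_t^y)^{1/2} − 1)² ≤ th(y). Since X ≥ X^y, Chebyshev's inequality gives

$$\mathbb P(X_t-t\beta(y)\le-y/2)\le25\,th(y).\tag{9}$$

The function β is continuous. Comparing integrands gives

$$h(y')\le4h(y),\qquad|\beta(y')-\beta(y)|\lesssim yh(y)\qquad(y/2\le y'\le y).\tag{10}$$

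Let t*(y) = sup{t : f′(t) ≥ β(y)} ∈ [0,∞]. The function F_y increases up to t*(y) and decreases afterwards. By (1),

$$F_y(s)\le5(s/t)^\varepsilon F_y(t)\qquad(s\le t\le t^*(y)).\tag{11}$$

The assumption on X means that h(y) → ∞ as y → 0. Under (a), continuity of β shows that y_t → 0 as t → 0. For small t we then have β ≤ f′(t) on (y_t,y₀], and β(y_t) = f′(t) if y_t > 0.

### Necessity

Suppose T = inf{t > 0 : X_t > f(t)} is positive almost surely. Since X_s^y ≤ X_{s−} + y,

$$M^y_s\le e^{1+F_y(s)}\qquad(s\le T).\tag{12}$$

*Step 1: sup F_y → ∞ as y → 0.* Suppose sup F_y ≤ A. Optional stopping at T∧δ, with (8) and (12), gives

$$1\le e^{A+1}\mathbb P(T\le\delta)+e^{(A+1)/2}e^{-\delta h(y)/16}.$$

Choose δ so that the first term is at most 1/2. Then h(y) is bounded, so y is bounded away from 0.

This proves (a), because β(y) ≥ f′(0+) implies F_y ≤ 0. It also shows that τ(y) ≤ t*(y) for small y.

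*Step 2: condition (b).* Fix η ≤ 1/100 with 5η^ε ≤ 1/4. Let y be small, say y ≤ y₁, and let s ≤ ητ(y). Then F_y(s) ≤ 1/4 by (11), and ℙ(T < s) ≤ 1/4 because τ(y) → 0. With (9), this gives

$$\mathbb P\big(T\ge s,\ X_{s-}+y>f(s)+y/4\big)\ge1/2.$$

At most one time s ≤ T has X_s > f(s). The compensation formula therefore yields

$$1\ge\int\!\!\int\mathbb P(T\ge s,\ X_{s-}+y>f(s))\,ds\,\nu(dy)\ge\frac\eta2\int_{(0,y_1]}\tau\,d\nu .$$

*Step 3: condition (c).* For small t with y_t > 0, Step 1 gives K(t) = sup F_{y_t} ≥ 2. Also F_{y_t}(s) = K(t)Γ(t,1;s,f(s)).

If (c) fails, take μ from Lemma 6, supported on t < δ. Stop M^{y_t} at T∧Lt. On {T > Lt} its value is at most 1/e, by (2). On {T ≤ Lt} use (12). Integrating against μ gives

$$1=\int\mathbb E M^{y_t}_{T\wedge Lt}\,d\mu\le e^{-1}+eC_0\,\mathbb P(T\le L\delta).$$

This is false for small δ.

### Sufficiency

Assume (a)–(c). Apply Lemma 7 with p_n = n^{−2} to the martingales M^{y_n(t)}, where

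$$y_n(t)=c(t)/K_n(t)=\max\{y_t,\ c(t)/\kappa_n\}.$$

For large n and t ∈ B_n^*, we have y_n(t) < y₀ and β ≤ f′(t) on [y_n(t),y₀].

Suppose X_s > f(s) with s ∈ [t_n/2,t_n]. Let Y be the largest positive jump up to time s, with Y = 0 if there is none. Note that Y → 0 as s → 0. Put V = V_{κ_n}(s,X_s).

*Case 1: Y ≤ y_n(t) for all t ∈ V.* No jump is capped, so M_s^{y_n(t)} ≥ e^{K_nΓ} ≥ e^{K_n−C₁} on V. Thus E_n occurs, which happens for only finitely many n.

*Case 2: Y > y_n(t) for some t ∈ V.* Choose y = 2^{−j} with y/2 < Y ≤ y. For small s we have y ≤ y₀, so β(y) ≤ f′(t). Writing t* = t*(y), we get s ≤ Lt ≤ Lt*.

The affine function v ↦ (c(t) + vf′(t) − vβ(y))/y is nondecreasing and dominates F_y. At v = s it exceeds F_y by c(t)D(t,s)/y ≤ C₁. Hence F_y(s) ≥ F_y(v) − C₁ for all v ≤ s.

Let S be the first time of a jump in (y/2,y]. Since S ≤ s and M_s^y > e^{F_y(s)}, the event

$$\Omega_y=\Big\{S\le Lt^*,\ \ \sup_{v\ge S}M^y_v\ge e^{F_y(S\wedge t^*)-C_1}\Big\}$$

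occurs. As j → ∞ when s → 0, it remains to prove that Σ_j ℙ(Ω_{2^{−j}}) < ∞.

Apply the maximal inequality to the supermartingale (M^y)^{1/2} from time S. Then use M_S^y ≤ eM_{S−}^y, the compensation formula and (8). This gives

$$\mathbb P(\Omega_y)\lesssim\nu((y/2,y])\int_0^{Lt^*}e^{-vh(y)/16-F_y(v\wedge t^*)/2}\,dv.\tag{13}$$

The integrand is nonincreasing and at most 1, so the integral is at most L times the integral over [0,t*]. We claim it is ≲ ρ := τ(y)∧t*. This is clear if ρ = t* or ρ = 1/h(y). Otherwise F_y(ρ) = 1, and (11) gives F_y(v) ≥ (v/ρ)^ε/5 on [ρ,t*], which proves the claim.

Finally, let y′ ∈ (y/2,y] and v ≤ η′ρ, where η′ is a small constant. By (10) and (11),

$$F_{y'}(v)\le 10\eta'^{\,\varepsilon}+C\eta'\le1,\qquad vh(y')\le4\eta'\le1.$$

Hence τ(y′) ≥ η′ρ, and so ℙ(Ω_y) ≲ ∫_{(y/2,y]}τ dν. Condition (b) and the Borel–Cantelli lemma finish the proof. ∎

## 5. Proofs of Theorem 2 and Proposition 4

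**Theorem 2 for Lévy processes.** Take t_n = 2^n. Estimates (8)–(11) hold for all y > 0.

For sufficiency, note that y_n(t) ≥ c(t)/(4 log n) → ∞ uniformly on B_n^*, and that β(y) ≤ f′(t) for all y ≥ y_n(t). The argument of Section 4 applies with y = 2^j. In Case 2 we have j → ∞ as n → ∞, because Y > y_n(t).

For necessity, let T_a = inf{t : X_t > f(t) + a}. Then π(a) = ℙ(T_a < ∞) → 0 as a → ∞. For y ≥ a, (12) becomes M_s^y ≤ e^{2+F_y(s)} for s ≤ T_a. The three steps change as follows.

1. Take a = y and let δ → ∞. This gives 1 ≤ e^{A+2}π(y) whenever sup F_y ≤ A. Hence sup F_y → ∞ as y → ∞. Since β(y) ≥ f′(t) forces sup F_y ≤ c(t)/y, every y_t is finite.
2. Fix a with π(a) ≤ 1/4. Step 2 applies to T_a and all large y ≥ 4a, and shows that the jump integral converges.
3. The function y_t is nondecreasing. If it is bounded, then K(t) ≳ t^ε and the second integral converges by (7). Otherwise y_t → ∞. If the integral diverged, Step 3 would give 1 ≤ e^{−1} + e²C₀π(a) for every a, which is false.

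**Theorem 2 for random walks.** Put X_n^y = Σ_{i≤n} min(ξ_i,y), and define M_n^y as before. Only large y occur in the argument. Write ζ = min(ξ₁/y,1). As y → ∞ we have ζ → 0, so β(y)/y → 0, h(y) → 0 and τ(y) → ∞. Moreover,

$$H(y)=\tfrac12\log\mathbb Ee^{\zeta}-\log\mathbb Ee^{\zeta/2}\asymp\operatorname{Var}(e^{\zeta/2})\asymp h(y).$$

For the lower bound on the variance, choose b such that ν restricted to [−b,b] is not concentrated at a point. Comparison with an independent copy gives

$$\operatorname{Var}(e^{\zeta/2})\gtrsim\mathbb E\big[\min(1,(\xi_1-\xi_2)^2/y^2);|\xi_2|\le b\big]\gtrsim y^{-2}+\mathbb E\big[\min(1,\xi_1^2/y^2);|\xi_1|>2b\big]\gtrsim h(y).$$

Also β(y) = y𝔼(e^ζ−1) + O(yh(y)). So (8)–(10) hold for large y, with other constants.

The proof above now applies with sums in place of time integrals, and with these adjustments.

- The overshoot bound becomes M_n^y ≤ e^{3+F_y(n−1)} for 1 ≤ n ≤ T_a.
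- In Step 2, use X_{n−1} for 1 ≤ n ≤ ητ(y), with a smaller η. Since β(y) = o(y), the margin y/4 becomes y/8.
- In Step 3, stop at T_a∧⌈Lt⌉ and apply Lemma 6 at s = T_a − 1. The lemma extends to s = 0 by continuity.
- The sum replacing the integral in (13) is at most a constant times that integral, because the integrand is nonincreasing and h ≤ 1. ∎

**Proof of Proposition 4.** In unbounded variation, limsup X_t/t = ∞ by Rogozin [22]. In bounded variation, X_t/t tends to the drift [1]. So we may assume that the drift is ℓ. Write X_t − ℓt = S_t^+ − S_t^−, with independent driftless subordinators.

For necessity, let s ≤ min{g^{−1}(y), y/m(y)}/8. Then g(s) ≤ y/8, and ℙ(S_s^− ≥ y/2) ≤ 2sm(y)/y ≤ 1/4. The compensation argument of Step 2, restricted to those s with ℙ(T < s) ≤ 1/4, shows that the integral converges.

For sufficiency, discard the positive jumps larger than 1. Split S^+ = S¹ + S² according to whether g^{−1}(y) ≤ y/m(y) or not. Let ν¹ and ν² be the Lévy measures.

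We have ∫g^{−1}dν¹ < ∞, and g(t)/t is nondecreasing. Fristedt's test ([12]; [1, §III.4]) gives S_t¹ = o(g(t)). If g vanishes near 0, then ν¹ is finite and S¹ also vanishes near 0.

We also have ∫(y/m(y))ν²(dy) < ∞. By Bertoin's test [2], 0 is irregular for (0,∞) for the process S² − S^−. Hence S^+ ≤ g + S^− near 0. ∎

## 6. Proof of Theorem 3

The assumption on f gives f ≍ c ≍ tf′ and

$$(s/t)^{1-\eta}\le f(s)/f(t)\le(s/t)^{1/3+\eta}\qquad(s\le t).\tag{14}$$

So f is admissible and setting (II) applies, with t_n = 2^{−n}. Let J be the first integral in the theorem. The second converges exactly when Σω(B_n) < ∞. Put T = inf{t > 0 : |X_t| > f(t)}.

**The jump condition is necessary.** Suppose T > 0 almost surely. A jump larger than 2f(s) at a time s ≤ T forces s = T. Hence

$$\mathbb E\int_0^{T\wedge 1}G(X_{s-},2f(s))\,ds\le1.$$

By (H1), ∫₀¹G(0,2Af(s))ds < ∞. By (14), J < ∞. We assume J < ∞ from now on.

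**A summable error term.** Let χ(v) = min(v,v³) and

$$g(z,r)=\frac1r+\int_{|y|\le1}\chi(|y|/r)\,\nu(z,dy).$$

For small r and |z| ≤ r we have g(z,r) ≲ g(0,r). To see this, bound the integral by ∫₀¹G(z,ρ) d_ρχ(ρ/r). The range ρ < Ar³ contributes O(1), since G(z,ρ) ≲ ρ^{−2}. On the remaining range use (H1). It follows that G(z,ar) ≲ g(0,r) for each fixed a > 0.

By (14), ∫₀¹χ(ρ/f(t))dt ≲ f^{−1}(ρ) for ρ ≤ 1. So J < ∞ implies ∫₀¹g(0,f(t))dt < ∞. Therefore

$$p_n=n^{-2}+t_n\,g(0,f(t_n))$$

is summable.

**The martingales.** For (t,u) ∈ B_n^*, k ≥ 0 and ℓ ≥ 1, put ξ = ku/c(t) and

$$\Lambda(z)=\xi\cdot b(z)+\tfrac12\xi\cdot Q(z)\xi+\int\big(e^{\min(\xi\cdot y,\ell)}-1-\xi\cdot y\mathbf 1_{|y|\le1}\big)\nu(z,dy).$$

By Itô's formula,

$$M_s=\exp\Big(\xi\cdot X_s-\sum_{s'\le s}(\xi\cdot\Delta X_{s'}-\ell)^+-\int_0^s\Lambda(X_{s'-})\,ds'\Big)$$

is a local martingale.

Let r = f(Lt_n) and |z| ≤ r. Expand the exponential to second order on |y| ≤ r. Bound the integrand by Ce^ℓ|ξ||y| on r < |y| ≤ 1, and by e^ℓ on |y| > 1. This gives

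$$|\Lambda(z)-\tfrac12\xi\cdot\Sigma(z,r)\xi|\lesssim e^\ell(1+k)^3g(0,r).$$

Put v(t) = t|Σ(0,f(t))|/f(t)². Using (H2) and |Σ(0,r) − Σ(0,f(t))| ≤ r²G(0,f(t)), we obtain

$$t\,\big|\Lambda(z)-\tfrac12\xi\cdot\Sigma(0,f(t))\xi\big|\lesssim e^\ell(1+k)^3p_n+k^2v(t)/n.\tag{15}$$

If v is bounded, the right side tends to 0 uniformly for k ≤ 2 log(1/p_n) and e^ℓ ≤ p_n^{−1/2}. By the definition of K,

$$\tfrac12\xi\cdot\Sigma(0,f(t))\xi=\frac k{K(t,u)}\cdot\frac{kf'(t)}{c(t)}.\tag{16}$$

**Sufficiency.** Suppose Σω(B_n) < ∞. If v(t) ≥ 1, then K(t′,u) ≲ 1 for t′ ∈ [t,2t] and u in a cap of fixed size around a top eigenvector of Σ(0,f(t)). This region has ω-mass ≳ 1. So v(t) < 1 for small t.

Apply Lemma 7 to the martingales with k = K_n(t,u) and ℓ = ½ log(1/p_n). Put

$$T_n=t_n\wedge\inf\{s:|X_s|>f(s\vee(t_n/2))\}.$$

Since k ≤ 4ℓ, only jumps larger than c(t_n/(2L))/4 can be capped. Such a jump occurs by time T_n with probability ≲ p_n. So almost surely there is none for large n.

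For such n, suppose |X| exceeds f somewhere in [t_n/2,t_n]. Then x = X_{T_n} and s = T_n∨(t_n/2) satisfy |x| ≥ f(s). By (15), (16) and f′ > 0,

$$\log M_{T_n}\ge K_n\Gamma(t,u;s,x)-1\qquad\text{on }B_n^*.$$

Thus E_n occurs. By Lemma 7, this happens only finitely often.

**The second condition is necessary.** Suppose T > 0 almost surely. We first show that v is bounded near 0. Take k = ℓ = 1, t ∈ (t_n/2,t_n], and u a top eigenvector of Σ(0,f(t)). For large n, (15) and c ≤ f give tΛ(z) ≥ v(t)/4 − 1 for |z| ≤ r. So M ≲ 1 up to time T∧t, and optional stopping gives

$$1\lesssim\mathbb P(T\le t)+e^{-v(t)/4}.$$

Hence v is bounded, and K ≥ k₀ for some k₀ > 0 and all small t.

Suppose Σω(B_n) = ∞. Redefine K to be ∞ on each set B_n ∩ {K > 2 log(1/p_n)}. By (7), this removes only finite mass. Take μ from Lemma 6, supported on t < δ with δ small.

For (t,u) with K(t,u) < ∞, use the martingale with k = K(t,u) and ℓ = 1, stopped at T∧Lt. It is bounded. By (15), (16) and (2), its final value is at most e^{−k₀/2} on {T > Lt}. On {T ≤ Lt} it is at most

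$$e^2\exp\big(K\,\Gamma(t,u;T,X_{T-})\big),\qquad\text{where }|X_{T-}|\le f(T).$$

Integrating against μ gives 1 ≤ e^{−k₀/2} + e²C₀ℙ(T ≤ Lδ). This is false for small δ. ∎

## References

1. J. Bertoin, *Lévy Processes*, Cambridge University Press, 1996.
2. J. Bertoin, Regularity of the half-line for Lévy processes, *Bull. Sci. Math.* 121 (1997).
3. J. Bertoin, R. Doney, R. Maller, Passage of Lévy processes across power law boundaries at small times, *Ann. Probab.* 36 (2008).
4. L. Breiman, A delicate law of the iterated logarithm for non-decreasing stable processes, *Ann. Math. Statist.* 39 (1968).
5. S. Cho, P. Kim, J. Lee, General law of iterated logarithm for Markov processes: limsup law, arXiv:2102.01917.
6. A. Dvoretzky, P. Erdős, Some problems on random walk in space, *Proc. Second Berkeley Symp.* (1951).
7. U. Einmahl, LIL type behavior of multivariate Lévy processes at zero, arXiv:1806.07184.
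8. U. Einmahl, D. Li, Some results on two-sided LIL behavior, *Ann. Probab.* 33 (2005).
9. P. Erdős, On the law of the iterated logarithm, *Ann. of Math.* 43 (1942).
10. K. B. Erickson, The strong law of large numbers when the mean is undefined, *Trans. Amer. Math. Soc.* 185 (1973).
11. W. Feller, The law of the iterated logarithm for identically distributed random variables, *Ann. of Math.* 47 (1946).
12. B. Fristedt, Sample function behavior of increasing processes with stationary, independent increments, *Pacific J. Math.* 21 (1967).
13. A. Khintchine, Zwei Sätze über stochastische Prozesse mit stabilen Verteilungen, *Mat. Sb.* 3 (1938).
14. M. Klass, Toward a universal law of the iterated logarithm I, II, *Z. Wahrsch. Verw. Gebiete* 36 (1976), 39 (1977).
15. F. Kühn, Upper functions for sample paths of Lévy(-type) processes, arXiv:2102.06541.
16. H. R. Lerche, *Boundary Crossing of Brownian Motion*, Springer, 1986.
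17. J. Mijnheer, *Sample Path Properties of Stable Processes*, Math. Centre Tracts 59, 1975.
18. I. Petrovskii, Zur ersten Randwertaufgabe der Wärmeleitungsgleichung, *Compositio Math.* 1 (1935).
19. W. Pruitt, General one-sided laws of the iterated logarithm, *Ann. Probab.* 9 (1981).
20. W. Pruitt, An integral test for subordinators, in *Random Walks, Brownian Motion, and Interacting Particle Systems*, Birkhäuser, 1991.
21. H. Robbins, D. Siegmund, Boundary crossing probabilities for the Wiener process and sample sums, *Ann. Math. Statist.* 41 (1970).
22. B. Rogozin, Local behavior of processes with independent increments, *Theory Probab. Appl.* 13 (1968).
23. T. Sasai, K. Miyabe, A. Takemura, Erdős–Feller–Kolmogorov–Petrowsky law of the iterated logarithm for self-normalized martingales: a game-theoretic approach, *Ann. Probab.* 47 (2019).
24. M. Savov, Small time two-sided LIL behavior for Lévy processes at zero, *Probab. Theory Related Fields* 144 (2009); Small time one-sided LIL behavior for Lévy processes at zero, *J. Theoret. Probab.* 23 (2010).
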